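\documentclass[twoside,centertags]{amsart}
\usepackage{amssymb}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\D}{\mathbb D}
\newcommand{\bb}{\mathfrak b}
\newcommand{\dn}{{\downarrow}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\To}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Cyl}{Cyl}
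\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title[Existence of enhancements]{Existence of enhancements for triangulated categories and derivators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize, in purely triangulated terms, the countable triangulated categories which are homotopy categories of stable $\infty$-categories. They are those which can be enlarged infinitely many times by a weak form of the category of arrows. In particular, the base of a triangulated derivator has an enhancement whenever it is countable, and we show that this fails in cardinality $\aleph_3$. We also prove that a strong stable derivator with well generated base is the derivator of a presentable stable $\infty$-category.
\end{abstract}

\maketitle
\tableofcontents

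\section*{Introduction}

An \emph{enhancement} of a triangulated category $\T$ is a stable $\infty$-category $\C$ together with an exact equivalence $h\C\simeq\T$. Pretriangulated DG- and $A_\infty$-categories yield enhancements, and all enhancements of a $\mathbb Q$-linear category arise in this way. Some triangulated categories have none \cite{MSS07,RV20,DCM26,HL26,Zha26}, and others have several \cite{RSV26}. A basic problem is to recognize those which have one.

The usual approach is obstruction theory. One constructs an $A_\infty$-structure arity by arity, and the obstructions lie in Muro's truncated spectral sequences \cite{Mur20a}, which start from Hochschild cohomology. Muro related the first obstructions to the triangulation \cite{Mur20b}, and used this theory to construct and classify enhancements of finite categories \cite{Mur22}. For a general triangulated category the obstruction groups are out of reach, and each step involves more coherence data than the previous one.

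In this paper we give a necessary and sufficient condition which involves no coherence data. We say that a triangulated category $\T'$ is an \emph{arrow extension} of a full triangulated subcategory $\T$ if each $X\in\T$ fits into an exact triangle
\[W\To X\To V\To\Sigma W\]
in $\T'$ such that
\[\T'(Y,W)=0=\T'(V,Y)\qquad\text{for all }Y\in\T.\]
The basic example is the inclusion of $h\C$ in $h\Fun([1],\C)$ as the constant arrows, with $W=(0\to X)$ and $V=(X\to 0)$. A category is \emph{countable} if it has countably many isomorphism classes and countable morphism sets.

\begin{thmA}
The following conditions on a countable triangulated category $\T$ are equivalent:
\begin{enumerate}
\item $\T$ has an enhancement.
\item $\T$ is equivalent to the base of a triangulated derivator defined on finite direct categories.
\item There is a sequence $\T=\T_0,\T_1,\dots$ where each $\T_{n+1}$ is an f-category over $\T_n$ in the sense of Beilinson.
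\item There is a chain $\T=\T_0\subset\T_1\subset\cdots$ of arrow extensions.
\end{enumerate}
\end{thmA}

The content is that (4) implies (1). No compatibility is required between the steps of the chain, and the $\T_n$ may have any size for $n>0$. When morphism sets are finite, it is enough to have chains of every finite length (Corollary \ref{finite}). Hence the lack of an enhancement is then witnessed by a finite stage.

Derivators are the other classical remedy for the defects of triangulated categories. They go back to Grothendieck and Heller, with variants due to Keller \cite{Kel91}, Franke \cite{Fra96} and Maltsiniotis \cite{Mal07}. An $\infty$-category $\C$ defines a prederivator $\D_\C(I)=h\Fun(I,\C)$. It is natural to ask whether every strong derivator is of this form. Theorem A concerns the base category. For derivators defined on all small categories we recover the whole derivator.

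\begin{thmB}
Let $\D$ be a strong stable derivator defined on all small categories, with locally small values and base $\T$.
\begin{enumerate}
\item For any set $\mathcal S$ of objects of $\T$, the full subprederivator of diagrams with values isomorphic to objects of $\mathcal S$ is equivalent to $\D_\C$ for a small $\infty$-category $\C$.
\item If $\T$ is well generated, e.g.~compactly generated, then $\D\simeq\D_\C$ for a presentable stable $\infty$-category $\C$.
\end{enumerate}
\end{thmB}

For finite diagrams the general answer is negative, so the countability hypothesis in Theorem A cannot be dropped.

\begin{thmC}
There is a triangulated derivator defined on finite direct categories whose base has cardinality $\aleph_3$ and admits no enhancement.
\end{thmC}

The closest earlier results known to us are the following. Beilinson \cite{Bei87} and Keller \cite{Kel91} used f-categories and towers to construct functors out of derived categories. Heller \cite{Hel97}, Franke \cite{Fra96} and Cisinski \cite{Cis08} proved universal properties of spaces and spectra among derivators, which we use for Theorem B. Renaudin \cite{Ren09} identified the derivators of combinatorial model categories with those \emph{presented} as localizations of presheaf derivators, and his work gives the uniqueness of $\C$ in Theorem B (2). Arlin \cite{Arl20a,Arl20b} studied the embedding of $\infty$-categories in prederivators and the associated representability problems. Stable derivators which are not strong, and hence not representable, were found by Lagkas-Nikolos \cite{Lag18}. Zhang \cite{Zha26} constructed triangulated categories without enhancement whose small thick subcategories have one. Our example for Theorem C is of this kind, and it exploits the failure of Brown representability studied in \cite{CKN01}.

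The proof of Theorem A rests on the following observation. An arrow extension allows us to attach a cell along any given morphism while keeping the cells semiorthogonal, and semiorthogonality makes the passage to subcomplexes functorial. By attaching cells in all possible ways, as in a Fra\"iss\'e limit, we obtain a functor to $\T$ from a category of finite labeled posets. This is a cofibration category, with Thomason's Dwyer maps \cite{Tho80} as cofibrations. An argument in the style of Waldhausen's approximation theorem \cite{Wal85} shows that its homotopy category is $\T$.

We do not claim that the enhancement in Theorem A is linear over a given ground ring, nor that it recovers the derivator in (2) beyond its base. We also leave open whether every derivator as in Theorem B is globally representable.

The first two sections contain preliminaries. Sections \ref{cells} and \ref{generic} deal with cell attachments, and Sections \ref{realization} and \ref{enhancement} construct the enhancement. The last two sections, which are independent of this construction, prove Theorems B and C.

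\section{Background on triangulated and cofibration categories}\label{background}

Triangulated subcategories are strictly full. We write $\Hom^*(X,Y)=0$ if $\Hom(X,\Sigma^nY)=0$ for all $n\in\mathbb Z$. Given exact triangles $X\to Z\to Y\to\Sigma X$ and $X'\to Z'\to Y'\to \Sigma X'$ with $\Hom^*(X,Y')=0$, any morphism $Z\to Z'$ extends uniquely to a morphism of triangles \cite[1.1.9]{BBD82}.

Let $\mathcal X,\mathcal Y$ be triangulated subcategories with $\Hom(\mathcal X,\mathcal Y)=0$. The objects $Z$ which fit into such a triangle with $X\in\mathcal X$ and $Y\in\mathcal Y$ form the triangulated subcategory $\mathcal X*\mathcal Y$ generated by $\mathcal X$ and $\mathcal Y$. Both $X$ and $Y$ are exact functors of $Z$, and the first one is right adjoint to the inclusion of $\mathcal X$.

A \emph{cofibration category} \cite{Bro73,Szu16} is a category $\K$ with an initial object $\varnothing$ and subcategories of \emph{weak equivalences} and \emph{cofibrations}, containing the isomorphisms, subject to the following axioms. Weak equivalences satisfy 2-out-of-6. All maps $\varnothing\to K$ are cofibrations. Push-outs of cofibrations exist and are cofibrations, and they are acyclic if the original cofibration is. Any map is a cofibration followed by a weak equivalence.

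Let $\C$ be the $\infty$-categorical localization of $\K$. We need the following facts, see \cite{Bro73} and \cite[\S\S7.5--7.6]{Cis19}.
\begin{enumerate}
\item[(L1)] $\C$ has finite colimits, and $\K\to\C$ preserves $\varnothing$ and push-outs along cofibrations. Any morphism of $h\C$ has the form $w^{-1}\varphi$, with $\varphi$ in $\K$ and $w$ a weak equivalence.
\item[(L2)] The homotopy category of spans $\bullet\leftarrow\bullet\to\bullet$ in $\C$ is the localization of the category of spans of two cofibrations in $\K$ at the objectwise weak equivalences.
\item[(L3)] A right exact functor between finitely cocomplete $\infty$-categories is an equivalence if it induces an equivalence of homotopy categories.
\end{enumerate}

For derivators we follow \cite{Mal07,Gro13}, with the variance of $\D_\C$. A derivator is \emph{strong} if $\D(I\times J)\to\D(I)^J$ is full and essentially surjective for every finite free category $J$. It is \emph{triangulated} if it is strong and stable. Its values are then triangulated categories, and restrictions and Kan extensions are exact functors. Its \emph{base} is the value at the terminal category.

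\section{Mayer--Vietoris functors}

For an element $s$ of a poset $S$ we put $\dn s=\{t\mid t\le s\}$ and $\partial s=\{t\mid t<s\}$. From here to the end of Section \ref{enhancement}, these sets are always finite. We denote by $\LL(S)$ the lattice of finite down-sets of $S$. Fix a triangulated category $\T$.

\begin{defn}
A \emph{Mayer--Vietoris functor} on $S$ is a functor $\rho\colon\LL(S)\to\T$ with $\rho(\varnothing)=0$, together with morphisms $\delta\colon\rho(A\cup B)\to\Sigma\rho(A\cap B)$ which are natural in $(A,B)$. We require that the sequence
\[\rho(A\cap B)\xrightarrow{(+,-)}\rho(A)\oplus\rho(B)\xrightarrow{(+,+)}\rho(A\cup B)\xrightarrow{\ \delta\ }\Sigma\rho(A\cap B)\]
induces long exact sequences under $\T(Y,-)$ and $\T(-,Y)$ for all $Y$, and that it is an exact triangle if $\rho(B)=0$. An inclusion inverted by $\rho$ is a \emph{$\rho$-equivalence}.
\end{defn}

If $A\cap B\subset A$ is a $\rho$-equivalence then so is $B\subset A\cup B$. Two morphisms out of $\rho(A)$ and $\rho(B)$ which agree on $\rho(A\cap B)$ extend to $\rho(A\cup B)$. Mayer--Vietoris functors can be pulled back along maps $\LL(K)\to\LL(S)$ preserving $\varnothing$, unions and intersections.

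\begin{lem}\label{local}
Consider a natural transformation between Mayer--Vietoris functors on $S$ which commutes with $\delta$. If it is invertible at each $\dn s$ then it is invertible.
\end{lem}

\begin{proof}
Let $A\neq\varnothing$ be a finite down-set without a greatest element, and let $s\in A$ be maximal. Then $A$ is the union of the smaller down-sets $A\setminus\{s\}$ and $\dn s$. Use induction and the five lemma.
\end{proof}

\begin{defn}
The \emph{cylinder} of a poset map $\varphi\colon K\to L$ is
\[\Cyl(\varphi)=K\amalg K^+\amalg L,\]
where $K^+=\{k^+\mid k\in K\}$ is a copy of $K$. Its order is determined by requiring that the coproduct $K\amalg L$ be a down-set and that
\[\dn k^+=\dn k\cup(\dn k)^+\cup\dn\varphi(k).\]
A Mayer--Vietoris functor $\rho$ on $\Cyl(\varphi)$ is \emph{level} if $\dn k\subset\dn k^+$ and $\dn\varphi(k)\subset\dn k^+$ are $\rho$-equivalences for all $k\in K$.
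\end{defn}

We write $\Lambda_k=\dn k^+\setminus\{k,k^+\}$. This is the cylinder of $\partial k\to\dn\varphi(k)$.

\begin{lem}\label{cylinder}
Let $K$ and $L$ be finite, and let $\rho$ be a Mayer--Vietoris functor on $\Cyl(\varphi)$. If $\dn\varphi(k)\subset\dn k^+$ is a $\rho$-equivalence for all $k$, then so is $L\subset\Cyl(\varphi)$.
\end{lem}

\begin{proof}
We argue by induction on the size of $K$, the empty case being trivial. Take $k\in K$ maximal and put $M=\Cyl(\varphi)\setminus\{k,k^+\}$. By induction, $L\subset M$ and $\dn\varphi(k)\subset\Lambda_k$ are $\rho$-equivalences. Hence so is the inclusion of $\Lambda_k=M\cap\dn k^+$ in $\dn k^+$, and therefore so is $M\subset M\cup\dn k^+=\Cyl(\varphi)$.
\end{proof}

\begin{defn}
Let $\rho$ be a Mayer--Vietoris functor on $S$. An element $s\in S$ \emph{realizes} a morphism $x\colon\rho(\partial s)\to X$ if $x$ is the composite of $\rho(\partial s)\to\rho(\dn s)$ and an isomorphism.
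\end{defn}

\section{Attaching cells in a chain of arrow extensions}\label{cells}

Fix a chain of arrow extensions $\T=\T_0\subset\T_1\subset\cdots$. We work in its union. Let $\T^\perp$ consist of the objects which receive only zero morphisms from $\T$, let $\B=\T*\T^\perp$, and let
\[\gamma\colon\B\To\T\]
be the right adjoint of the inclusion. It is exact, it is the identity on $\T$, and it vanishes on $\T^\perp$.

\begin{defn}
A \emph{configuration} on a finite poset $S$ consists of objects $E_s\in\B$, $s\in S$, and an object $G$ in the triangulated subcategory they generate, such that
\begin{align*}
\Hom^*(E_s,E_t)&=0\quad\text{unless }t\le s,&\Hom^*(E_s,Y)&=0\quad\text{for all }Y\in\T.
\end{align*}
\end{defn}

For $D\subset S$, let $\A_D\subset\B$ be the triangulated subcategory generated by the $E_s$ with $s\in D$. If $A$ is a down-set then $\Hom(\A_A,\A_{S\setminus A})=0$. Hence there is a canonical morphism $G_A\to G$ with $G_A\in\A_A$ and cone in $\A_{S\setminus A}$. For down-sets $A\subset B$, the decomposition $\A_B=\A_A*\A_{B\setminus A}$ gives an exact triangle
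\begin{equation}\label{relative}
G_A\To G_B\To G_{B/A}\To\Sigma G_A,\qquad G_{B/A}\in\A_{B\setminus A}.
\end{equation}
Its first term is indeed $G_A$ by the octahedral axiom. By the uniqueness property recalled in Section \ref{background}, these triangles are functorial in the pair $(A,B)$. Their terms are also exact functors of $G\in\A_S$.

\begin{prop}
A configuration defines a Mayer--Vietoris functor with $\rho(A)=\gamma G_A$.
\end{prop}

\begin{proof}
For any down-sets $A$ and $B$, the morphism $G_{A/A\cap B}\to G_{A\cup B/B}$ is a natural transformation of exact functors of $G$. For $G=E_s$ it is the identity of $E_s$ if $s\in A\setminus B$, and the identity of $0$ otherwise. Hence it is always invertible. Define $\delta$ by applying $\gamma$ to
\[G_{A\cup B}\To G_{A\cup B/B}\cong G_{A/A\cap B}\To\Sigma G_{A\cap B}.\]
This is natural in $(A,B)$.

The triangles \eqref{relative} of the pairs $(A\cap B,A)$ and $(B,A\cup B)$ are linked by a morphism which is invertible on third terms. After applying $\gamma$, the usual diagram chase gives the long exact sequences. If $\rho(B)=0$ then $\gamma G_{A\cup B}\cong\gamma G_{A\cup B/B}$, so the Mayer--Vietoris sequence is isomorphic to the image under $\gamma$ of the first of these triangles.
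\end{proof}

The following result is the only place where the arrow extensions are used.

\begin{prop}\label{attach}
Suppose given a configuration on $S$, a down-set $A\subset S$, and a morphism $x\colon\rho(A)\to X$ in $\T$. Add to $S$ a maximal element $s$ with $\partial s=A$. There is a configuration on $S\cup\{s\}$ whose Mayer--Vietoris functor extends $\rho$, and for which $s$ realizes $x$.
\end{prop}

\begin{proof}
Choose an exact triangle $X'\to\rho(A)\xrightarrow{x}X\to\Sigma X'$ in $\T$. Compose its first map with the counit $\rho(A)\to G_A$ and form an exact triangle
\[X'\To G_A\To F\To\Sigma X'.\]
Then $F\in\B$ and $\gamma F\cong X$ under $\rho(A)$. Take $n$ such that $\T_n$ contains all the $E_t$, $t\in S$, and hence $F$. In $\T_{n+1}$ there is an exact triangle
\[W\To F\To V\To\Sigma W,\qquad\Hom(\T_n,W)=0=\Hom(V,\T_n).\]
Since $W\in\T^\perp$, we have $V\in\B$ and $\gamma F\cong\gamma V$. Let $E_s\in\B$ be the cone of the composite $G_A\to F\to V$.

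We check orthogonality. By the octahedral axiom, $E_s$ is an extension of $\Sigma W$ by $\Sigma X'$. For $t\in S$ we have $\Hom^*(E_t,X')=0=\Hom^*(E_t,W)$, so $\Hom^*(E_t,E_s)=0$. Now let $Y$ be an object of $\T$, or $Y=E_t$ with $t\in S\setminus A$. Then $\Hom^*(G_A,Y)=0=\Hom^*(V,Y)$, so $\Hom^*(E_s,Y)=0$.

Let $G'$ be the cone of $\Sigma^{-1}E_s\to G_A\to G$. This completes the new configuration. The morphism $G\to G'$ has cone $E_s$, so it identifies the triangles \eqref{relative} of $G$ and $G'$ for down-sets of $S$. Finally, the octahedral axiom gives a morphism $V\to G'$ under $G_A$ with cone $G_{S/A}\in\A_{S\setminus A}$. Since $V\in\A_{\dn s}$, we get $G'_{\dn s}\cong V$ under $G_A$. Thus $s$ realizes $x$.
\end{proof}

\section{A generic Mayer--Vietoris functor}\label{generic}

We first show that a level cylinder can be built by attaching cells in pairs.

\begin{lem}\label{fill}
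Let $\varphi\colon K\to L$ be a map of finite posets and let $k\in K$ be maximal. Let $\rho$ be a level Mayer--Vietoris functor on $\Cyl(\varphi)\setminus\{k,k^+\}$. Suppose that $\rho$ is extended over $k$ so that $k$ realizes $\rho(\partial k)\to\rho(\Lambda_k)$. Then there is a morphism $x\colon\rho(\partial k^+)\to\rho(\Lambda_k)$ such that any further extension in which $k^+$ realizes $x$ is level.
\end{lem}

\begin{proof}
We have $\partial k^+=\Lambda_k\cup\dn k$ and $\Lambda_k\cap\dn k=\partial k$. The identity of $\rho(\Lambda_k)$ and the isomorphism $\rho(\dn k)\cong\rho(\Lambda_k)$ agree on $\rho(\partial k)$, so they extend to a morphism $x$. If $k^+$ realizes $x$, then $\dn k\subset\dn k^+$ and $\Lambda_k\subset\dn k^+$ are $\rho$-equivalences. So is $\dn\varphi(k)\subset\Lambda_k$, by Lemma \ref{cylinder}.
\end{proof}

\begin{prop}\label{gen}
Let $\T$ be countable and admit an infinite chain of arrow extensions. There are a map $f\colon Q\to P$ of countable posets and a level Mayer--Vietoris functor $\rho$ on $\Cyl(f)$ with the following properties.
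\begin{enumerate}
\item[(G1)] For any $A\in\LL(P)$ and any $x\colon\rho(A)\to X$, there are infinitely many $p\in P$ with $\partial p=A$ which realize $x$.
\item[(G2)] For any $B\in\LL(Q)$ and any $p\in P$ with $f(B)\subset\dn p$, there are infinitely many $q\in Q$ with $\partial q=B$ and $f(q)=p$.
\item[(G3)] If $q\le q'$ in $Q$ and $f(q)=f(q')$, then $\dn q\subset\dn q'$ is a $\rho$-equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
We construct maps $f_n\colon Q_n\to P_n$ of finite posets, and configurations on $\Cyl(f_n)$ with level Mayer--Vietoris functors, starting with empty posets. There are two kinds of steps.

Given $A\in\LL(P_n)$ and $x\colon\rho(A)\to X$, we can add to $P_n$ a maximal element realizing $x$, by Proposition \ref{attach}. Given $B\in\LL(Q_n)$ and $p\in P_n$ with $f_n(B)\subset\dn p$, we can add to $Q_n$ a maximal element $q$ over $p$ with $\partial q=B$. In this case we extend the configuration over $q$ and $q^+$ by applying Proposition \ref{attach} twice, as prescribed by Lemma \ref{fill}.

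Each step extends the previous Mayer--Vietoris functor, so a step which is available at some stage remains available. If $X$ ranges over a skeleton of $\T$, only countably many steps are available at each stage. We can therefore arrange that every step which ever becomes available is performed infinitely often. The union satisfies (G1) and (G2).

For (G3), the inclusions of $\dn f(q)$ in $\dn q^+$ and in $\dn q'^+$ are $\rho$-equivalences, so $\dn q^+\subset\dn q'^+$ is one too. Now use the $\rho$-equivalences $\dn q\subset\dn q^+$ and $\dn q'\subset\dn q'^+$.
\end{proof}

\section{The realization of finite posets}\label{realization}

We fix the data of Proposition \ref{gen}. Let $\K$ be the category of finite posets $K$ equipped with a poset map $K\to P$, called the \emph{labeling}. Morphisms preserve the order and the labels. Finite down-sets of $Q$ are labeled by $f$, and those of $P$ by the inclusion.

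\begin{prop}\label{R}
There is a functor $R\colon\K\to\T$ with the following properties.
\begin{enumerate}
\item[(R1)] The restriction of $R$ to the down-sets of any $K\in\K$ is a Mayer--Vietoris functor. The morphism $\delta\colon R(K_1\cup K_2)\to\Sigma R(K_1\cap K_2)$ is natural for all morphisms $K_1\cup K_2\to L_1\cup L_2$ in $\K$ which take $K_i$ to $L_i$, $i=1,2$.
\item[(R2)] If $K$ and $L$ have greatest elements, then $R$ inverts any morphism $K\to L$ which preserves them.
\item[(R3)] For any $A\in\LL(P)$, the functors $R$ and $\rho$ are isomorphic on $\LL(A)$.
\end{enumerate}
\end{prop}

\begin{proof}
We show that $\rho$ has a pointwise left Kan extension along $\LL(Q)\to\K$. A \emph{chart} of $K$ is a pair $a=(A,u)$ with $A\in\LL(Q)$ and $u\colon A\to K$ in $\K$. We write $\rho(a)=\rho(A)$. Charts are ordered by extension. Two charts are \emph{compatible} if they agree on the intersection of their domains, and then their union is a chart. A chart is \emph{full} if, for each $k\in K$, the set $u^{-1}(\dn k)$ has a greatest element, and this element maps to $k$.

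If $(A,u)\le(A',u')$ are full, then $A\subset A'$ is a $\rho$-equivalence. This follows from (G3) and Lemma \ref{local}, applied to $\rho(u^{-1}D)\to\rho(u'^{-1}D)$ for $D\in\LL(K)$.

Any chart $(A,u)$ extends to a full one, with the new elements outside any given finite set. Indeed, by (G2) we can choose inductively, for each $k\in K$, a new element $q_k$ with the same label as $k$ and with
\[\partial q_k=u^{-1}(\dn k)\cup\{q_j\mid j<k\},\]
and we send $q_k$ to $k$. For $A=\varnothing$ we obtain a full chart which is an isomorphism onto $K$ and avoids the given finite set.

Let $a$ and $b$ be compatible charts, with $b$ full. Choose a full chart $n\ge a\cup b$ and define
\[t_{a,b}\colon\rho(a)\To\rho(n)\xleftarrow{\ \cong\ }\rho(b).\]
This does not change if we replace $n$ by a larger full chart. Hence two compatible choices of $n$ give the same morphism. Any two choices are compatible with a third one, whose new elements avoid both, so $t_{a,b}$ is well defined. It is natural in $a$. If $a,b,c$ are pairwise compatible and $b,c$ are full, we can use a single $n$ to see that
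\begin{equation}\label{cocycle}
t_{b,c}\,t_{a,b}=t_{a,c}.
\end{equation}

Fix a full chart $e$. For an arbitrary chart $a$, choose a full chart $b$ disjoint from $a$ and $e$, and put $j_a=t_{b,e}t_{a,b}$. If $c$ is a full chart disjoint from $a$, $b$ and $e$, then \eqref{cocycle} gives
\[t_{b,e}t_{a,b}=t_{c,e}t_{b,c}t_{a,b}=t_{c,e}t_{a,c}.\]
So $j_a$ does not depend on $b$. The $j_a$ form a cocone, and $j_e$ is the identity. Any cocone $(g_a)$ satisfies $g_a=g_bt_{a,b}$ whenever $t_{a,b}$ is defined, and hence $g_a=g_ej_a$. Therefore
\[R(K)=\colim_a\rho(a)\]
exists in $\T$, and $\rho(e)\to R(K)$ is invertible for every full chart $e$. Composing charts with morphisms of $\K$ makes $R$ a functor.

Let $K=K_1\cup K_2$ be a union of down-sets. The composites
\[\rho(A)\xrightarrow{\ \delta\ }\Sigma\rho(u^{-1}K_1\cap u^{-1}K_2)\To\Sigma R(K_1\cap K_2)\]
form a cocone, which defines $\delta$ on $R(K)$. Its naturality follows from that of $\delta$ on $\LL(Q)$. A chart which is an isomorphism identifies $R$ and $\delta$ on $\LL(K)$ with a restriction of $\rho$. This proves (R1).

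For (R2) it suffices to treat the inclusion $\{k\}\to K$ of a greatest element. Take $q\in Q$ with $\partial q=\varnothing$ and the same label as $k$. Then $\{q\}$ is a full chart of $\{k\}$. Extend it to a full chart of $K$. The domain of the latter is $\dn q'$ for some $q'\ge q$ with the same label, so (G3) applies.

For (R3), choose $B\in\LL(Q)$ which maps isomorphically onto $A$. For $D\in\LL(A)$, let $B_D\subset B$ be its preimage. Both arrows in
\[\rho(D)\To\rho(B_D\cup B_D^+\cup D)\longleftarrow\rho(B_D)\cong R(D)\]
are invertible when $D$ has a greatest element, since $\rho$ is level. By Lemma \ref{local} they are always invertible.
\end{proof}

A \emph{weak equivalence} in $\K$ is a morphism inverted by $R$.

\begin{prop}\label{embed}
Any object of $\K$ is connected by a zig-zag of weak equivalences to a finite down-set of $P$.
\end{prop}

\begin{proof}
Let $\ell\colon K\to P$ be the labeling, and let $A\in\LL(P)$ contain its image. By (G1) and Lemma \ref{fill}, the inclusion of $A$ extends to an embedding of $\Cyl(K\to A)$ as a down-set of $P$ on which $\rho$ is level. Let $\ell'(k)$ and $\ell^+(k)$ be the images of $k$ and $k^+$. Then $(K,\ell')$ is isomorphic to a down-set of $P$.

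It suffices to connect $(K,m)$ to $(K,\ell^+)$ for $m=\ell$ and $m=\ell'$. In both cases $m\le\ell^+$, and $\dn m(k)\subset\dn\ell^+(k)$ is a weak equivalence by (R3). Label $K\times[1]$ by $m$ on $K\times\{0\}$ and by $\ell^+$ on $K\times\{1\}$. We claim that both inclusions $K\to K\times[1]$ are weak equivalences.

By (R1) and Lemma \ref{local} we may assume that $K=\dn k$. The upper inclusion is then a weak equivalence by (R2). The labelings are morphisms $(K,m)\to\dn m(k)$ and $K\times[1]\to\dn\ell^+(k)$ in $\K$, and they are also weak equivalences by (R2). They compare the lower inclusion with $\dn m(k)\subset\dn\ell^+(k)$, which proves the claim.
\end{proof}

\section{The enhancement}\label{enhancement}

A \emph{cofibration} in $\K$ is, up to isomorphism, the inclusion of a down-set $K\subset L$ such that, for each $l\in L$, the set $K\cap\dn l$ is empty or has a greatest element $r(l)$.

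\begin{prop}
The category $\K$ is a cofibration category.
\end{prop}

\begin{proof}
Cofibrations are closed under composition, and they include isomorphisms and the maps $\varnothing\to K$. The push-out of a cofibration $K\subset L$ along $\varphi\colon K\to K'$ is
\[L'=K'\amalg(L\setminus K).\]
Both parts keep their order, and the only further relations are $k'<l$ whenever $r(l)$ is defined and $k'\le\varphi r(l)$. Hence $K'\subset L'$ is a cofibration. If $\varphi$ is also a cofibration, then $L$ and $K'$ are down-sets of $L'$ with intersection $K$.

A morphism $\varphi\colon K\to K'$ factors as $K\subset\Cyl(\varphi)\to K'$, where $k^+$ has the same label as $k$ and both map to $\varphi(k)$. The first map is a cofibration. The inclusion $\dn\varphi(k)\subset\dn k^+$ has a retraction preserving greatest elements, so it is a weak equivalence. By Lemma \ref{cylinder}, $K'\subset\Cyl(\varphi)$ is a weak equivalence, and so is its retraction.

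Next we show that, if $\varphi$ is a weak equivalence, then so is $L\to L'$. We use induction on the size of $L\setminus K$. Let $l\in L\setminus K$ be maximal, and let $l'$ be its image in $L'$. The map $L\setminus\{l\}\to L'\setminus\{l'\}$ is a weak equivalence by induction, and $\dn l\to\dn l'$ is one by (R2). The map $K\cap\dn l\to K'\cap\dn l'$ is either $\varnothing\to\varnothing$ or $\dn r(l)\to\dn\varphi r(l)$, so it is a weak equivalence. Its push-out $\partial l\to\partial l'$ is a weak equivalence by induction. The claim now follows from (R1) and the five lemma.

Finally, let $K\subset L$ be an acyclic cofibration and let $\varphi$ be arbitrary. Factor $\varphi$ as a cofibration $K\subset M$ followed by a weak equivalence. Then $M\to L\cup_KM$ is a weak equivalence by (R1), and $L\cup_KM\to L'$ is one by the previous paragraph. Hence so is $K'\to L'$.
\end{proof}

\begin{thm}\label{main}
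The $\infty$-categorical localization $\C$ of $\K$ is stable, and $R$ induces an exact equivalence $h\C\simeq\T$.
\end{thm}

\begin{proof}
We also denote the induced functor by $R\colon h\C\to\T$. It is conservative by (L1), and it preserves finite coproducts by (R1). By Proposition \ref{embed}, (R3) and (G1), any morphism $R(K)\to X$ is the composite of some $R(g)$ with an isomorphism, where $g\colon K\to L$ is in $h\C$. Taking $K=\varnothing$, we see that $R$ is essentially surjective.

Given $x\colon R(K)\to R(L)$, apply this property to $(x,1)\colon R(K\amalg L)\to R(L)$. We obtain a morphism $(g,w)\colon K\amalg L\to L'$. Then $w$ is invertible and $R(w^{-1}g)=x$, so $R$ is full.

By (R1), the Mayer--Vietoris sequence of the push-out of two cofibrations is natural in the span. By (L2), any span $L_1\leftarrow K\to L_2$ in $\C$, with push-out $M$, therefore has a Mayer--Vietoris sequence
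\begin{equation}\label{mv}
R(K)\To R(L_1)\oplus R(L_2)\To R(M)\xrightarrow{\ \delta\ }\Sigma R(K),
\end{equation}
natural in the homotopy category of spans. It induces long exact sequences, and it is an exact triangle if $R(L_2)=0$.

Suppose that $g,g'\colon K\to L$ satisfy $R(g)=R(g')$. Let $c\colon L\to M$ be their coequalizer in $\C$, i.e.~the push-out of the fold map $K\amalg K\to K$ along $(g,g')$. By \eqref{mv}, $R(c)$ has a retraction. Since $R$ is full and conservative, $c$ has a retraction in $h\C$. As $cg=cg'$, we get $g=g'$. Thus $R$ is an equivalence of categories.

In particular $\varnothing$ is terminal in $h\C$. Since $\C$ has finite colimits, free homotopy classes of maps $S^n\to\Map(K,\varnothing)$ correspond to morphisms $S^n\otimes K\to\varnothing$ in $h\C$. Hence $\Map(K,\varnothing)$ is contractible, and $\C$ is pointed.

The sequence \eqref{mv} for the span $0\leftarrow K\to0$ gives a natural isomorphism $\theta\colon R\Sigma\cong\Sigma R$. So the suspension of $\C$ is an equivalence by (L3), and $\C$ is stable \cite[Corollary 1.4.2.27]{Lur17}.

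For $g\colon K\to L$ with cofiber $M$, the connecting morphism $d\colon M\to\Sigma K$ is induced by the map of spans from $L\leftarrow K\to0$ to $0\leftarrow K\to0$. By naturality, $\theta R(d)=\delta$. Therefore $(R,\theta)$ takes the exact triangle of $g$ to the exact triangle \eqref{mv}.
\end{proof}

\begin{proof}[Proof of Theorem A]
Theorem \ref{main} shows that (4) implies (1). If $\C$ is an enhancement, then $\D_\C$ is a triangulated derivator. Moreover, the finitely filtered objects of $\C$ form a stable $\infty$-category whose homotopy category is an f-category over $h\C$, and this construction can be iterated. So (1) implies (2) and (3).

Let $\D$ be a triangulated derivator. Consider the projection $p\colon I\times[1]\to I$ and its sections $i_0,i_1$. The functor $p^*$ is exact and fully faithful, with left adjoint $i_1^*$ and right adjoint $i_0^*$. For $X\in\D(I)$, let $V$ be the cone of the counit $W=i_{1!}X\to p^*X$. Then $i_0^*W=0=i_1^*V$, so $\D(I\times[1])$ is an arrow extension of $\D(I)$. Taking $\T_n=\D([1]^n)$, we see that (2) implies (4).

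An f-category $\mathcal F$ over $\T$ \cite[Appendix]{Bei87} has an automorphism $s$ and a natural transformation $\alpha\colon 1\to s$. Its axioms give, for $X,Y\in\T$, that $\mathcal F(Y,s^{-1}X)=0$ and that $\alpha$ induces a bijection $\mathcal F(X,Y)\to\mathcal F(s^{-1}X,Y)$. Hence $\mathcal F$ is an arrow extension, with $W=s^{-1}X$. So (3) implies (4).
\end{proof}

An arrow extension of $\T$ is also an arrow extension of any triangulated subcategory of $\T$. Therefore, if a category of any size satisfies (2), (3) or (4), all its countable triangulated subcategories have enhancements.

\begin{cor}\label{finite}
A countable triangulated category $\T$ with finite morphism sets has an enhancement if and only if it admits chains of arrow extensions of every finite length.
\end{cor}

\begin{proof}
Choose a chain of length $m$ for each $m$, and continue it by identities. Take the termwise ultraproduct of these chains along a non-principal ultrafilter. Each step is an arrow extension for almost all $m$, so we obtain an infinite chain of arrow extensions starting at an ultrapower of $\T$. The diagonal functor from $\T$ to this ultrapower is exact, and it is fully faithful because morphism sets are finite. Now apply Theorem A. The converse is clear.
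\end{proof}

\begin{rem}
Finite chains play the role of truncated $A_\infty$-structures. For $n\ge14$, gluing a pretriangulated $A_n$-category to itself along the diagonal bimodule gives a pretriangulated $A_{n-1}$-category \cite{RV20}, and this is an arrow extension on homotopy categories. So a pretriangulated $A_{m+13}$-structure yields a chain of length $m$.
\end{rem}

\section{Derivators defined on all small categories}

Let $\D$ and $\T$ be as in Theorem B. For a small category $I$, let $\mathcal P(I)$ be the $\infty$-category of presheaves of spaces, with Yoneda embedding $y$, and let $\Sp(I)=\Fun(I^\op,\Sp)$. Evaluation at $\Sigma^\infty_+y$ is an equivalence from the category of cocontinuous morphisms $\D_{\Sp(I)}\to\D$ to $\D(I)$ \cite{Hel97,Cis08,Tab08,Col19}.

Let $F$ be the morphism corresponding to $X\in\D(I)$. Each of its components has a right adjoint by Brown representability \cite{Nee01}. Since $F$ is cocontinuous, these form a right adjoint morphism of derivators $U$ \cite[\S2]{Gro13}. We obtain an adjunction
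\[F_0=F\Sigma^\infty_+\colon\D_{\mathcal P(I)}\rightleftarrows\D\colon\Omega^\infty U=U_0.\]
Restricting $X$ along a functor $i$ replaces $F_0$ by $F_0i_!$ and $U_0$ by $i^*U_0$.

\begin{lem}\label{cones}
Suppose given $X\in\D(I)$ and a set of morphisms $x_a\colon F_0Z_a\to Y_a$ in $\T$, with $Z_a\in\mathcal P(I)$. There are a full embedding $i\colon I\to I'$, an extension $X'\in\D(I')$ of $X$, and maps $i_!Z_a\to N_a$ in $\mathcal P(I')$ which the functor $F_0'$ of $X'$ takes to the $x_a$, up to isomorphisms $F_0'N_a\cong Y_a$. Each value of $X'$ is isomorphic to a value of $X$ or to some $Y_a$.
\end{lem}

\begin{proof}
Write $Z_a=\hocolim_{J_a}yu_a$ for a functor $u_a\colon J_a\to I$ from a small category. Let $I''$ be the disjoint union of $I$ and the $J_a$, with an additional morphism $j\to c$ for each $j\in J_a$ and each morphism $u_a(j)\to c$ in $I$. Let $X''$ be the pull-back of $X$ along the projection $I''\to I$. Form $\iota\colon I''\subset I'$ by adding, for each $a$, an object $v_a$ which receives exactly one morphism from each object of $J_a$.

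The value of $\iota_!X''$ at $v_a$ is $\hocolim_{J_a}u_a^*X=F_0Z_a$. Let $X'$ be a homotopy push-out of
\[\bigoplus_av_{a!}Y_a\longleftarrow\bigoplus_av_{a!}F_0Z_a\To\iota_!X''.\]
Since $v_{a!}$ is extension by zero, $X'$ restricts to $X''$ and has value $Y_a$ at $v_a$. The canonical morphism from $\hocolim_{J_a}X'$ to this value is $x_a$.

Let $N_a$ be the push-out in $\mathcal P(I')$ of
\[i_!Z_a=\hocolim_{j\in J_a}yu_a(j)\longleftarrow\hocolim_{j\in J_a}y(j)\To y(v_a).\]
The functor $F_0'$ inverts the left arrow and takes the right arrow to $x_a$. As it preserves homotopy push-outs, $i_!Z_a\to N_a$ has the required property.
\end{proof}

\begin{prop}\label{counit}
For any set $\mathcal S$ of objects of $\T$ there is a diagram $X\in\D(I)$, with values isomorphic to objects of $\mathcal S$, such that the counit $F_0U_0Y\to Y$ is invertible for all $Y\in\mathcal S$.
\end{prop}

\begin{proof}
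Start with $I_0=\varnothing$. Obtain $X_{n+1}\in\D(I_{n+1})$ from $X_n\in\D(I_n)$ by applying Lemma \ref{cones} to the counits at all $Y\in\mathcal S$. Let $I=\bigcup_nI_n$, with inclusions $i_n$, and let $X$ be the homotopy colimit of the sequence $i_{n!}X_n$ in the triangulated category $\D(I)$. The restriction of this sequence to $I_n$ is eventually constant, so we get compatible isomorphisms $X_n\cong i_n^*X$.

Fix $Y\in\mathcal S$. The presheaf $U_0Y$ is the colimit of the sequence $Z_n=i_{n!}i_n^*U_0Y$. By construction, the counit $F_0Z_n\to Y$ is the image of a map $Z_n\to N_n$ followed by an isomorphism $F_0N_n\cong Y$, where $N_n$ is in the image of $i_{n+1!}$. The adjoint $N_n\to U_0Y$ of this isomorphism factors through $Z_{n+1}$. By adjunction, the composite $Z_n\to N_n\to Z_{n+1}$ is the transition map.

Thus the sequence $F_0Z_n$ is interleaved, over $Y$, with the constant sequence $Y$. The Milnor sequence now shows that $\T(Y,W)\to\T(F_0U_0Y,W)$ is bijective for all $W$.
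\end{proof}

\begin{proof}[Proof of Theorem B]
Choose $X$ as in Proposition \ref{counit}, and let $\C\subset\mathcal P(I)$ be the full subcategory on the objects $U_0Y$, $Y\in\mathcal S$. Isomorphisms in a derivator are detected pointwise. Hence the counit is invertible on diagrams with values in $\mathcal S$, and the unit is invertible on diagrams with values in $\C$. This proves (1).

For (2), let $\kappa$ be a regular cardinal such that $\T$ is $\kappa$-well generated, and let $\mathcal S$ be a skeleton of the subcategory $\T^\kappa$ of $\kappa$-compact objects. We will show that the counit $FUY\to Y$ is always invertible.

First let $Y\in\T^\kappa$. The terminal presheaf is $U_00$, so it is killed by $F_0$. Hence $F\Sigma^\infty$ agrees with $F_0$ on pointed presheaves. We have
\[UY=\colim_n\Sigma^{-n}\Sigma^\infty U_0\Sigma^nY,\]
and the counit maps the image under $F$ of each term isomorphically onto $Y$. So $FUY\cong Y$.

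Now put $\mathcal U=h\Sp(I)$. The functor $F$ takes the compact generators of $\mathcal U$ into $\T^\kappa$, so it takes $\mathcal U^\kappa$ into $\T^\kappa$. We use the following facts from \cite[\S\S6.9--6.10]{Kra10}. The restricted Yoneda functor $H_\T\colon Y\mapsto\T(-,Y)|_{\T^\kappa}$ takes values in the abelian category of functors which preserve $\kappa$-small products. There, $\kappa$-filtered colimits are exact and pointwise. The functor $H_\T$ is conservative and preserves coproducts, and $H_\T Y$ is the $\kappa$-filtered colimit of the representables which map to it. The same holds for $\mathcal U$, and $H_\T F$ factors as $H_{\mathcal U}$ followed by a functor preserving colimits.

Consequently, for $W\in\T^\kappa$ and any $Y\in\T$,
\[\T(W,FUY)=\int^{A\in\mathcal U^\kappa}\T(FA,Y)\otimes\T(W,FA).\]
The right-hand side depends only on $H_\T Y$, and it commutes with $\kappa$-filtered colimits in this variable. Its map to $\T(W,Y)$ is bijective for $Y\in\T^\kappa$, hence for all $Y$. So the counit is always invertible.

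As in (1), $U$ is an equivalence from $\D$ to $\D_\C$, where $\C\subset\Sp(I)$ is the full subcategory on the image of $U$. This is the right orthogonal of the kernel of $F$. The kernel of an exact coproduct-preserving functor between well generated categories is generated by a set \cite[\S7.4]{Kra10}. Hence $\C$ is presentable and stable.
\end{proof}

\section{A triangulated derivator without enhancement}

We construct a morphism which exists locally, with enough coherence to be glued into a derivator, but which cannot exist in any enhancement.

A \emph{diagram} in this section is a contravariant functor from the ordinal $\omega_3$ to $\mathbb Q$-vector spaces. Let $P_\lambda$ be the projective diagram represented by $\lambda<\omega_3$. The constant diagram $\mathbb Q=\colim_\lambda P_\lambda$ has projective dimension $4$ by Mitchell's theorem \cite{Mit73}. Truncating its bar resolution, we obtain an exact sequence of diagrams of cardinality at most $\aleph_3$,
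\[0\To A\To Y^0\To Y^1\To Y^2\To Y^3\To\mathbb Q\To0,\]
whose class $\xi\in\operatorname{Ext}^4(\mathbb Q,A)$ is non-zero.

Complexes of diagrams $M^0\to M^1\to M^2\to M^3$ are the modules over a linear category $\bb$, whose objects $b_{\lambda,j}$ corepresent $M\mapsto M^j(\lambda)$. We consider three kinds of $\bb$-modules:
\begin{align*}
Y&=(Y^0\to Y^1\to Y^2\to Y^3),\\
S_\lambda&=(P_\lambda\to0\to0\to0),\\
S&=(\mathbb Q\to0\to0\to0)=\colim_\lambda S_\lambda.
\end{align*}
The module $S_\lambda$ has the projective resolution $b_{\lambda,3}\to b_{\lambda,2}\to b_{\lambda,1}\to b_{\lambda,0}$. Therefore
\[\mathbf R\!\Hom_\bb(S_\lambda,Y)=Y^\bullet(\lambda),\qquad\mathbf R\!\Hom_\bb(S,Y)=\mathbf R\!\Hom(\mathbb Q,Y^\bullet),\]
where the last complex is computed in the derived category of diagrams.

\begin{lem}\label{phantom}
Any morphism $S\to\Sigma^3Y$ in $D(\bb)$ vanishes when precomposed with a morphism from a perfect complex.
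\end{lem}

\begin{proof}
It corresponds to a morphism $\mathbb Q\to\Sigma^3Y^\bullet$. Its composite with $\Sigma^3Y^\bullet\to\mathbb Q$ is a scalar $c$ with $c\,\xi=0$, so $c=0$. Its restriction to $S_\lambda$ is $c\in H^3(Y^\bullet(\lambda))=\mathbb Q$. Finally, any morphism from a perfect complex to $S$ factors through some $S_\lambda$.
\end{proof}

Let $\bb_\lambda\subset\bb$ be the full subcategory on the $b_{\mu,j}$ with $\mu\le\lambda$. The modules $S$ and $S_\lambda$ have the same restriction to $\bb_\lambda$. Let $\mathcal E_\lambda$ be the component of the mapping space $\Map_{D(\bb_\lambda)}(S,\Sigma^3Y)$ corresponding to $1\in H^3(Y^\bullet(\lambda))$. It is $2$-connected, since $H^1(Y^\bullet)=H^2(Y^\bullet)=0$.

Restriction makes $\lambda\mapsto\mathcal E_\lambda$ a contravariant functor. Let $\mathcal E\to\omega_3$ be the associated right fibration. For $\lambda\le\mu$, its mapping spaces from $(\lambda,e)$ to $(\mu,e')$ are path spaces of $\mathcal E_\lambda$, so they are simply connected. Hence the homotopy $(2,1)$-category of $\mathcal E$ is $\omega_3$.

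Let $\mathcal N=\Fun([1],\Perf(\mathbb Q))$ be the $\mathbb Q$-linear stable $\infty$-category freely generated by an arrow $g\colon u\to v$. A point $e\in\mathcal E_\lambda$ defines an exact functor $e_*\colon\mathcal N\to D(\bb_\lambda)$ which takes $g$ to $e$. Let $\C(\lambda,e)$ be the stable $\infty$-category of triples
\[(K,N,K\to\Sigma e_*N),\qquad K\in\Perf(\bb_\lambda),\quad N\in\mathcal N.\]
It contains $\Perf(\bb_\lambda)$ and $\mathcal N$ as full subcategories, and naturally
\begin{equation}\label{glued}
\Map_{\C(\lambda,e)}(K,N)\simeq\Map_{D(\bb_\lambda)}(K,e_*N).
\end{equation}
For $\lambda\le\mu$ and $e\in\mathcal E_\mu$, the $\infty$-category $\C(\lambda,e|_{\bb_\lambda})$ is the full subcategory of $\C(\mu,e)$ on the triples with $K\in\Perf(\bb_\lambda)$. So $\C(-)$ is a functor on $\mathcal E$, with exact and fully faithful transition functors.

\begin{proof}[Proof of Theorem C]
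Prederivators on finite direct categories form a $(2,1)$-category. Therefore the functor $(\lambda,e)\mapsto\D_{\C(\lambda,e)}$ factors through $\omega_3$. Let $\D$ be its colimit. The transition morphisms are fully faithful and commute with Kan extensions. Each axiom of a triangulated derivator can be checked on finitely many objects at a time, so $\D$ is a triangulated derivator. Its base $\T$ has a skeleton of cardinality $\aleph_3$.

The category $\T$ contains $\bb$ as a full subcategory, with no morphisms of non-zero degree between its objects. It also contains the morphism $g\colon u\to v$. By \eqref{glued}, the graded $\bb$-modules represented by $u$ and $v$ are $S$ and $\Sigma^3Y$. Moreover, there is a morphism $s\colon S_\lambda\to u$ with $gs\neq0$, because $e$ is non-zero.

Suppose that $\T$ has an enhancement. The mapping spectra between objects of $\bb$ are discrete, so the restricted Yoneda functor induces an exact functor $H\colon\T\to D(\bb)$, see \cite{SS03}. If $K$ lies in the triangulated subcategory generated by $\bb$, then $HK$ is perfect and $H$ is bijective on morphisms out of $K$.

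The cohomology of each of $Hu$ and $Hv$ is concentrated in a single degree, so $Hu\cong S$ and $Hv\cong\Sigma^3Y$. Lemma \ref{phantom} gives $H(g)H(s)=0$. Hence $gs=0$, a contradiction.
\end{proof}

\end{document}
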